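\documentclass[11pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}

\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\e{\varepsilon}
\def\ddbar{i\partial\bar{\partial}}
\def\dv{\operatorname{div}}

\begin{document}

\title[K\"ahler-Einstein metric and spectral gap]{K\"ahler-Einstein metric and spectral gap\\ on weakly pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset{\mathbb C}^n$ be a bounded pseudoconvex domain with $C^3$ boundary, and let $g$ be its complete K\"ahler-Einstein metric with ${\rm Ric}=-g$. We prove: (1) The metric $g$ satisfies a linear isoperimetric inequality, so the bottom of its spectrum is positive. (2) The essential spectrum of $g$ lies in $[1/4,\infty)$. No assumption is made on the type of the boundary. The constant $1/4$ is attained in every dimension, and for $n\ge 2$ the K\"ahler form need not be $d$-bounded.
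\end{abstract}

\maketitle

\section{Introduction}

By the theorems of Cheng-Yau \cite{CY80} and Mok-Yau \cite{MokYau}, every bounded pseudoconvex domain $\Omega\subset{\mathbb C}^n$ carries a unique smooth strictly plurisubharmonic (psh) function $\varphi$ such that
\begin{equation}\label{eq:MA}
\det(\varphi_{j\bar k})=e^{\varphi}
\end{equation}
and the metric $g=2\sum\varphi_{j\bar k}\,dz_j\,d\bar z_k$ is complete. This is the {\it K\"ahler-Einstein metric} of $\Omega$, normalized by ${\rm Ric}=-g$. We call $\varphi$ the {\it potential} of $\Omega$ and put $\omega=\ddbar\varphi$. The {\it bottom of the spectrum} is
$$
\lambda(\Omega)=\inf\left\{\int_\Omega|\nabla u|^2dV\Big/\int_\Omega u^2dV:\ 0\neq u\in C_0^\infty(\Omega)\right\},
$$
where $\nabla$ and $dV$ refer to $g$. The bottom $\lambda_{\rm ess}(\Omega)$ of the essential spectrum is obtained by requiring $u$ to vanish on larger and larger compact sets (cf. \cite{DonnellyLi}). For the unit disc, both numbers equal $1/4$.

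The upper bound is well understood. A theorem of Munteanu \cite{Munteanu} gives $\lambda(\Omega)\le\frac{n^2}{2(n+1)}$, with equality for the ball. Equality holds for further classes of strictly pseudoconvex domains by Li-Tran \cite{LiTran} and Li-Wang \cite{LiWang}.

Lower bounds usually come from the method of Donnelly-Fefferman \cite{DonnellyFefferman} and Gromov \cite{Gromov}: there is a spectral gap as soon as $\omega$ is {\it $d$-bounded}, i.e., the differential of a bounded $1$-form. This covers strictly pseudoconvex domains. Yeung's work \cite{Yeung} yields $\lambda(\Omega)>0$ for uniformly squeezing domains. These include all bounded convex domains \cite{KimZhang}, but not all smooth pseudoconvex ones \cite{FornaessRong}. Donnelly \cite{Donnelly} treated the Bergman metric on several classes of weakly pseudoconvex domains. Recently, Choi-Jeong \cite{ChoiJeong} constructed on every bounded hyperconvex domain a complete K\"ahler metric whose spectrum can be computed, but their metrics are not Einstein in general. As far as we know, the following has remained open.

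\begin{problem}
Let $\Omega$ be a smoothly bounded pseudoconvex domain. Is $\lambda(\Omega)>0$? Is $\omega$ even $d$-bounded?
\end{problem}

The difficulty is that, near a weakly pseudoconvex point, one has neither an asymptotic expansion of $\varphi$ nor a scaling model in general. We answer both questions. The first answer is positive.

\begin{theorem}\label{th:Main}
Let $\Omega\subset{\mathbb C}^n$ be a bounded pseudoconvex domain with $C^3$ boundary. There is a constant $c>0$ such that
\begin{equation}\label{eq:Isoperimetric}
{\rm Area}_g(\partial U)\ge c\,{\rm Vol}_g(U)
\end{equation}
for all smoothly bounded open sets $U\subset\subset\Omega$. For every $\e>0$, one may take $c=1-\e$ if $U$ lies sufficiently close to $\partial\Omega$. Moreover,
$$
\lambda(\Omega)>0\quad\text{and}\quad\lambda_{\rm ess}(\Omega)\ge 1/4.
$$
\end{theorem}

The second answer is negative, so Theorem \ref{th:Main} cannot be obtained from $d$-boundedness of $\omega$. The same example shows that $1/4$ is optimal.

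\begin{proposition}\label{prop:Example}
For every $n\ge 2$, there is a bounded pseudoconvex domain $\Omega\subset{\mathbb C}^n$ with $C^\infty$ boundary such that $\lambda_{\rm ess}(\Omega)=1/4$ and $\omega$ is not $d$-bounded.
\end{proposition}

Theorem \ref{th:Main} rests on a description of the first two derivatives of $\varphi$ at the boundary. Let $D\varphi$ and $D^2\varphi$ be the Euclidean gradient and real Hessian, and let $\delta$ be the Euclidean distance to $\partial\Omega$. Let $\nu=D\rho/|D\rho|$ be the outer unit normal, where $\rho$ is a defining function.

\begin{theorem}\label{th:Boundary}
Let $\Omega$ be as in Theorem \ref{th:Main}. Uniformly as $z\to\partial\Omega$, we have $|D\varphi|\to\infty$ and
\begin{equation}\label{eq:Asymptotics}
\frac{D\varphi}{|D\varphi|}=\nu+o(1),\qquad
\frac{D^2\varphi}{|D\varphi|^2}=w\,\nu\otimes\nu+o(1),
\end{equation}
where the function $w:=D^2\varphi(\nu,\nu)/|D\varphi|^2$ is bounded near $\partial\Omega$ and satisfies
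\begin{equation}\label{eq:Half}
\limsup_{z\to\partial\Omega}w(z)\le 1/2.
\end{equation}
\end{theorem}

For comparison, $w$ tends to $1/(n+1)$ on the ball. Two further consequences are the following.

\begin{corollary}\label{cor:Growth}
Let $\Omega$ be as in Theorem \ref{th:Main}, and let $B(x,R)$ denote the closed geodesic balls of $g$. Then
$$
\liminf_{z\to\partial\Omega}\delta(z)|D\varphi(z)|\ge 2,\qquad
\liminf_{R\to\infty}\frac{\log{\rm Vol}_g\,B(x,R)}{R}\ge 1.
$$
\end{corollary}

The main step is to show that $\varphi$ almost decreases in every inward direction. We compare $\varphi$ with its translates, which is a technique of Walsh \cite{Walsh} (see \cite{Chen}, Lemma 2.4, for a version with H\"older error). A fixed translation is inward only on part of the boundary, and a global inward holomorphic vector field need not exist. We therefore let the translation vector range over a field of cones which is a union of graphs of {\it local} holomorphic vector fields.

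\section{Cone fields filled by holomorphic graphs}

In \S\S\,2--5, $\Omega$ is as in Theorem \ref{th:Main}. By Diederich-Forn{\ae}ss \cite{DF77}, we may fix a $C^3$ defining function $\rho$ such that $\hat\rho:=-(-\rho)^\eta$ is strictly psh on $\Omega$ for some $\eta>0$. We identify real tangent vectors with elements of ${\mathbb C}^n$, and write $(h,e)=\sum h_j\bar e_j$ and $\langle h,e\rangle=\Re(h,e)$. Vector subscripts denote complex derivatives in constant directions; for instance, $u_v=\sum u_jv_j$ and $u_{e\bar v}=\sum u_{j\bar k}e_j\bar v_k$.

\begin{proposition}\label{prop:Cone}
For every $0<\e<1$, there are constants $\e',t_0,C>0$ with the following property. Let $T=\{|\rho|<t_0\}$ be the corresponding collar of $\partial\Omega$. Then there is a closed set ${\mathcal C}\subset\overline T\times{\mathbb C}^n$ such that:
\begin{enumerate}
\item The fibre ${\mathcal C}_z$ over $z\in\overline T$ satisfies
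$$
\{h:\langle h,\nu(z)\rangle\le-\e|h|\}\subset{\mathcal C}_z\subset\{h:\langle h,\nu(z)\rangle\le-\e'|h|\}.
$$
\item If $z_0\in T$ and $0\ne h_0\in{\mathcal C}_{z_0}$, then there is a holomorphic map $X$ from a neighborhood of $z_0$ to ${\mathbb C}^n$ with $X(z_0)=h_0$, $X(z)\in{\mathcal C}_z$ and $|X'(z_0)|\le C|h_0|$.
\end{enumerate}
\end{proposition}

Put
$$
a(z,h):=-\sum\rho_j(z)h_j,
$$
so that $h$ points inward exactly when $\Re a>0$. A vector $v$ at $p\in\partial\Omega$ is {\it null} if $\rho_v(p)=\rho_{v\bar v}(p)=0$. Pseudoconvexity enters through the next lemma. It is a form of the observation of Boas-Straube \cite{BoasStraube} that the D'Angelo form is closed on null directions.

\begin{lemma}\label{lm:Null}
Let $v$ be a unit null vector at $p\in\partial\Omega$. There are numbers $\beta\in{\mathbb C}$ and $\mu\in{\mathbb R}$, bounded independently of $p$ and $v$, with the following property. If $X$ is a holomorphic vector field near $p$ with $a(p,X(p))\neq0$, then $b(z):=\log a(z,X(z))$ satisfies
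$$
b_{\bar v}(p)=\beta,\qquad b_{v\bar v}(p)=\mu.
$$
\end{lemma}

\begin{proof}
The Levi form is semi-positive, so $\rho_{e\bar v}(p)=0$ for every complex tangent vector $e$. Hence there is a bounded $\beta$ with $\rho_{e\bar v}=\beta\rho_e$ at $p$ for all $e\in{\mathbb C}^n$.

Let $Y=(\rho_{\bar1},\dots,\rho_{\bar n})/\sum|\rho_j|^2$ and $V=v-\rho_vY$. The real $C^1$ function $L=\sum\rho_{j\bar k}V_j\overline{V_k}$ is nonnegative on $\partial\Omega$ and vanishes at $p$. Thus $\partial L=\mu'\partial\rho$ at $p$, with $\mu'$ real and bounded. On the other hand, at $p$ we have
$$
L_e=\rho_{ev\bar v}-\beta\rho_{ev}-\bar\beta\rho_{e\bar v}
=\rho_{ev\bar v}-\beta\rho_{ev}-|\beta|^2\rho_e.
$$
With $\mu=\mu'+|\beta|^2$, this reads $\rho_{ev\bar v}=\beta\rho_{ev}+\mu\rho_e$.

Now write $a=a(z,X(z))$, $h=X(p)$ and $e=X'(p)v$. At $p$ we get
$$
a_{\bar v}=-\rho_{h\bar v}=\beta a,\qquad a_v=-\rho_{hv}-\rho_e,\qquad
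a_{v\bar v}=-\rho_{hv\bar v}-\rho_{e\bar v}=\beta a_v+\mu a.
$$
The formulas for $b=\log a$ follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Cone}]
On the set $\{\Re a>0\}$, define
$$
\theta=\arg a\in(-\pi/2,\pi/2),\qquad \ell=\log(|h|/|a|).
$$
Note that $\ell$ is bounded below. Fix $c$ with $\max\{3/2,\arccos\e\}<c<\pi/2$, and set
$$
F(z,h)=\theta^2+\sigma(\ell-K|z|^2)-A_1\rho-A_2\rho^2-c^2,
$$
$$
{\mathcal C}=\{(z,h):z\in\overline T,\ \Re a>0,\ F\le0\}\cup(\overline T\times\{0\}).
$$
The positive constants $K,\sigma,A_1,A_2,t_0$ will be chosen in this order.

Suppose that $\sigma$ and $t_0$ are small. If $h\ne0$ and $\langle h,\nu\rangle\le-\e|h|$, then $|\theta|\le\arccos\e$ and $\ell\le C_\e$, so $F<0$. Conversely, on $\{F\le0\}$ the function $|\theta|$ stays away from $\pi/2$ and $\ell$ is bounded above. Hence ${\mathcal C}$ is closed and (1) holds.

In proving (2), we may assume $|h_0|=1$ by homogeneity. If $F(z_0,h_0)<0$, a constant $X$ will do. For the remaining case we establish the following.

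\medskip
\noindent{\it Claim.} The constants $K,\sigma,A_1,A_2$ can be chosen so that the following holds whenever $p\in\partial\Omega$, $|h|=1$ and $F(p,h)=0$. We have $\partial_hF(p,h)\ne0$, and there is a holomorphic $X$ with $X(p)=h$ such that $F(z,X(z))$ has zero differential and negative definite complex Hessian at $p$.

\medskip
Let $N$ be the real multiple of $\nu(p)$ with $a(p,N)=1$. Put $a_0=a(p,h)$ and $\Gamma(v)=\rho_{hv}(p)$. Given complex linear forms $\gamma_1,\gamma_2$, consider
$$
X(z)=e^{\gamma_1(z-p)}\big(h+[a_0\gamma_2(z-p)+\Gamma(z-p)]N\big).
$$
We regard $\theta$, $\ell$, $F$ and $b=\log a$ as functions of $z$ by substituting $h=X(z)$. At $p$ we have $\partial b=\gamma_1+\gamma_2$, while $\gamma_0:=\partial\bar b$ does not depend on $\gamma_1,\gamma_2$. Therefore
\begin{align}
2i\,\partial\theta&=\gamma_1+\gamma_2-\gamma_0,\label{eq:dtheta}\\
2\,\partial\ell&=(N,h)(a_0\gamma_2+\Gamma)-\gamma_2-\gamma_0,\label{eq:dell}\\
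\partial F&=2\theta\,\partial\theta+\sigma(\partial\ell-K\partial|z|^2)-A_1\partial\rho.\label{eq:dF}
\end{align}
Until the Claim is proved, $C$ denotes constants depending only on $\rho$ and $\Omega$. Let $v$ be a unit null vector at $p$. By Lemma \ref{lm:Null}, we have $|\gamma_0(v)|\le C$, $\theta_{v\bar v}=\Im\mu=0$ and
$$
\ell_{v\bar v}=(\log|X|)_{v\bar v}-\mu\le C(1+|a_0\gamma_2(v)|^2).
$$
Fix $K\ge1$ large compared with $C$. Then
\begin{equation}\label{eq:NullHessian}
F_{v\bar v}\le 2|\theta_v|^2+\sigma\big(C|a_0\gamma_2(v)|^2-K/2\big).
\end{equation}
We now choose $\gamma_1,\gamma_2$ so that $\partial F(p)=0$.

{\it Case 1: $|\theta(p)|\ge1$.} Take $\gamma_2=0$. By (\ref{eq:dtheta})--(\ref{eq:dF}), the equation $\partial F=0$ determines $\gamma_1$ uniquely, and it gives $|\theta_v|\le C\sigma K$. So (\ref{eq:NullHessian}) is negative for small $\sigma$.

{\it Case 2: $|\theta(p)|\le1$.} Since $F(p,h)=0$, we have $\sigma\ell\ge c^2-1\ge1$, that is, $|a_0|\le e^{-1/\sigma}$. For small $\sigma$, the coefficient of $\gamma_2$ in (\ref{eq:dell}) thus has modulus at least $1/2$. Determine $\gamma_2$ by $\sigma(\partial\ell-K\partial|z|^2)=A_1\partial\rho$, and then $\gamma_1$ by $\partial\theta=0$. We get $\theta_v=0$ and $|\gamma_2(v)|\le CK$. So (\ref{eq:NullHessian}) is again negative for small $\sigma$.

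This fixes $\sigma$. In both cases $\partial F(p)$ depends nontrivially on $X'(p)$, so $\partial_hF(p,h)\neq0$.

Each case describes a compact set of pairs $(p,h)$, on which $\gamma_1,\gamma_2$ vary continuously. For any vector $v$, the number $F_{v\bar v}(p)$ depends on $X$ only through $h$ and $X'(p)v$. If $v$ is complex tangent, then $X'(p)v$ is independent of $A_1,A_2$. Hence
$$
F_{v\bar v}=Q(v)-A_1\rho_{v\bar v}\qquad\text{when }\rho_v(p)=0,
$$
where $Q$ is independent of $A_1,A_2$ and negative on unit null vectors. By compactness, this expression is negative on all unit complex tangent vectors once $A_1$ is large. Finally, $X$ does not depend on $A_2$, and the term $-A_2\rho^2$ contributes $-2A_2|\rho_v|^2$ to $F_{v\bar v}(p)$. For large $A_2$, the full complex Hessian is therefore negative definite. This proves the Claim.

\medskip
Now let $F(z_0,h_0)=0$, $|h_0|=1$, with $(z_0,h_0)$ near a pair $(p,h)$ as in the Claim. Since $\partial_hF\ne0$, a small change of the matrix $X'(p)$ gives an affine map $X$ with $X(z_0)=h_0$ such that $F(z,X(z))$ is critical at $z_0$. Its complex Hessian at $z_0$ is still negative definite. By compactness, this applies to all such $(z_0,h_0)$ with $z_0\in T$ if $t_0$ is small, and $X'(z_0)$ is uniformly bounded.

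Using $\partial_hF\neq0$ once more, we add to $X$ a holomorphic quadratic term in $z-z_0$ which cancels the pluriharmonic part of the second order Taylor polynomial of $F(z,X(z))$. This does not change the complex Hessian at $z_0$. Since $F$ is $C^2$, we obtain $F(z,X(z))\le0$ near $z_0$.
\end{proof}

\section{Almost monotonicity of the potential}

The sets $\{\rho<-1/j\}$ are strictly pseudoconvex for large $j$. Let $\rho_j$ be smooth functions which approximate $\rho+1/j$ sufficiently well in $C^2$. Then the domains $\Omega_j=\{\rho_j<0\}$ are smooth and strictly pseudoconvex, they increase to $\Omega$, and $\rho_j\to\rho$ in $C^2$. In this section and the next, $\varphi^{(j)}$ and $g^{(j)}$ denote the potential and the metric of $\Omega_j$. We use three known facts.

\begin{enumerate}
\item[(a)] The function $r_j=-\exp(-\varphi^{(j)}/(n+1))$ extends to a $C^2$ defining function of $\Omega_j$ (cf. \cite{CY80}).
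\item[(b)] $\varphi^{(j)}\to\varphi$ in $C^\infty_{\rm loc}(\Omega)$ (cf. \cite{CY80}, \cite{MokYau}).
\item[(c)] There is $c>0$, depending only on $n$ and ${\rm diam}\,\Omega$, such that $g\ge c|dz|^2$ and $g^{(j)}\ge c|dz|^2$. This is Yau's Schwarz lemma \cite{Yau78} for the inclusion into a ball. By (\ref{eq:MA}), the potentials are then uniformly bounded below.
\end{enumerate}

\begin{proposition}\label{prop:Monotone}
For every $0<\e<1$, there are constants $C,\tau,s>0$ and a neighborhood $T$ of $\partial\Omega$ such that for all large $j$,
\begin{equation}\label{eq:Monotone}
\varphi^{(j)}(z+h)\le\varphi^{(j)}(z)+C|h|^\tau
\end{equation}
whenever $z\in\Omega_j\cap T$, $|h|\le s$ and $\langle h,\nu(z)\rangle\le-\e|h|$. The same inequality holds for $\varphi$ on $\Omega\cap T$.
\end{proposition}

\begin{proof}
Take $T$ and ${\mathcal C}$ from Proposition \ref{prop:Cone}. By property (1), there are $s,c'>0$ such that for large $j$,
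\begin{equation}\label{eq:Inward}
\rho(z+h)\le\rho(z)-c'|h|,\qquad\rho_j(z+h)\le\rho_j(z)-c'|h|
\end{equation}
for all $(z,h)\in{\mathcal C}$ with $|h|\le s$. We may take $s$ as small as we like. Write $\psi=\varphi^{(j)}$ and consider
$$
\Phi(z,h)=\psi(z+h)-\psi(z)-C_1(|h|/s)^\tau
$$
on $\{(z,h)\in{\mathcal C}:z\in\Omega_j,\ |h|\le s\}$, where $0<\tau\le1$. It suffices to prove $\Phi\le0$ for suitable $C_1,\tau$ independent of $j$.

We first examine the boundary of this set. If $|h|=s$, then $z+h$ lies in a fixed compact subset of $\Omega$. So (b) and (c) give $\Phi\le0$ for large $C_1$. If $\rho(z)=-t_0$, then the segment from $z$ to $z+h$ lies in $\{\rho\le-t_0\}$, where $D\psi$ is uniformly bounded. Again $\Phi\le0$ for large $C_1$. Finally, (a) shows that $\psi+(n+1)\log(-\rho_j)$ is continuous on $\overline{\Omega}_j$. Suppose that $z\to\partial\Omega_j$ and $h\to h^*$. By (\ref{eq:Inward}), we get $\Phi\to-\infty$ if $h^*\neq0$, and $\limsup\Phi\le0$ if $h^*=0$.

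Consequently, if $\Phi$ is positive somewhere, then it has a positive maximum at a point $(z_0,h_0)$ with $z_0\in\Omega_j\cap T$ and $0<|h_0|<s$. Let $X$ be given by Proposition \ref{prop:Cone}(2), and put $P=C_1(|h_0|/s)^\tau$. The function $\Phi(z,X(z))$ has a local maximum at $z_0$. At this point,
$$
\ddbar|X|^\tau\le\frac\tau2|X|^{\tau-2}\,\ddbar|X|^2\le C\tau|h_0|^\tau\,\ddbar|z|^2.
$$
Together with (c), this gives
$$
0\le\ddbar\big[\psi(z+X(z))\big]\le(1+C\tau P)\,\ddbar\psi\qquad\text{at }z_0.
$$
Taking determinants and using (\ref{eq:MA}), we find
$$
e^{\psi(z_0+h_0)}\,|\det(I+X'(z_0))|^2\le(1+C\tau P)^ne^{\psi(z_0)}.
$$
Since $|X'(z_0)|\le C|h_0|$ and $s$ is small, it follows that
$$
\psi(z_0+h_0)-\psi(z_0)\le C_2\tau P+C_2|h_0|,
$$
with $C_2$ independent of $j$, $\tau$ and $C_1$. If $C_2\tau\le1/2$ and $C_1\ge2C_2s$, the right side is at most $P$. This contradicts $\Phi(z_0,h_0)>0$. The last assertion follows from (b).
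\end{proof}

We shall also need a crude growth bound on $\Omega_j$. Near $\partial\Omega_j$, strict pseudoconvexity gives $\ddbar r_j+i\partial r_j\wedge\bar\partial r_j/(2|r_j|)\ge0$. Hence
$$
\ddbar\varphi^{(j)}\ge\frac{n+1}2\,\frac{i\partial r_j\wedge\bar\partial r_j}{r_j^2}
$$
there, so that $|\nabla\log|r_j||\le\sqrt2$ with respect to $g^{(j)}$. Since $|r_j||D\varphi^{(j)}|$ is bounded, we obtain
\begin{equation}\label{eq:Crude}
|D\varphi^{(j)}(y)|\le C_{j,x}\,e^{2d_j(x,y)},\qquad x,y\in\Omega_j,
\end{equation}
where $d_j$ is the distance of $g^{(j)}$. Only the exponent needs to be independent of $j$.

\section{Boundary estimates for the derivatives of the potential}

The Laplace-Beltrami operator of $g$ is $\Delta=2\Box$, where $\Box=\sum\varphi^{k\bar l}\partial_k\partial_{\bar l}$. For a local holomorphic vector field $X$, differentiation of (\ref{eq:MA}) gives
\begin{equation}\label{eq:Linear}
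\Box f_X=f_X,\qquad f_X:=\sum_k\left(X_k\varphi_k+\frac{\partial X_k}{\partial z_k}\right).
\end{equation}
In particular, each Euclidean first derivative of $\varphi$ solves $\Delta u=2u$. For such functions we use the gradient estimate of Cheng-Yau.

\begin{theorem}[cf. \cite{CY75}]\label{th:Gradient}
On a complete Riemannian manifold of dimension $2n$ with ${\rm Ric}\ge-1$, let $u$ solve $\Delta u=2u$ on $B(x,2r)$, where $0<r\le1$. Then on $B(x,r)$,
$$
|\nabla u|\le\frac{C_n}r\sup_{B(x,2r)}|u|,\qquad\text{and}\qquad|\nabla\log u|\le\frac{C_n}r\ \text{ if }u>0.
$$
\end{theorem}

This follows from the harmonic case, applied to $u(x)\cos(\sqrt2\,t)$ on the product with a line. Set
$$
m=|D\varphi|,\qquad S(x,r)=\sup_{B(x,r)}m.
$$
The next two lemmas hold both for $(\Omega,\varphi)$ and for $(\Omega_j,\varphi^{(j)})$ with $j$ large, and their constants are independent of $j$. The functions $\delta$ and $\nu$ always refer to $\Omega$.

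\begin{lemma}\label{lm:Scale}
There are constants $C,c_0>0$, depending only on $n$, such that
\begin{equation}\label{eq:Scale}
|h|_g\le CS(x,2)|h|\ \ (h\in{\mathbb C}^n),\qquad|D^2\varphi|\le CS(x,2)^2\qquad\text{on }B(x,1).
\end{equation}
Moreover, $B(x,1)$ contains the Euclidean ball of radius $c_0/S(x,2)$ about $x$. In particular, $S(x,2)\ge c_0/\delta(x)$.
\end{lemma}

\begin{proof}
For a constant vector $h$, the form $\bar\partial\varphi_h$ is metrically dual to $h$. So $|h|_g\le C|\nabla\varphi_h|$, and Theorem \ref{th:Gradient} gives $|\nabla\varphi_h|\le CS(x,2)|h|$ on $B(x,1)$. This proves the first inequality. The second follows from $|D^2\varphi(h,e)|\le C|e|_g|\nabla\varphi_h|$. Since $B(x,1)$ is compact, the first inequality also shows that a segment starting at $x$ cannot leave $B(x,1)$ within Euclidean length $c_0/S(x,2)$.
\end{proof}

\begin{lemma}\label{lm:Direction}
For every $\e>0$, there is $\delta_\e>0$ such that
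$$
|D\varphi(x)-m(x)\nu(x)|\le\e\,S(x,2)\qquad\text{if }\delta(x)<\delta_\e.
$$
\end{lemma}

\begin{proof}
Assume $\e<1/2$, and write $S=S(x,2)$ and $\xi=D\varphi(x)-m(x)\nu(x)$. We may suppose $\xi\neq0$. The unit vector $e=\xi/|\xi|$ satisfies $\langle e,\nu\rangle\le0$ and $\langle D\varphi,e\rangle=|\xi|/2$ at $x$. Thus $h=e-2\e\nu(x)$ satisfies
$$
|h|\le2,\qquad\langle h,\nu(x)\rangle\le-\e|h|,\qquad\langle D\varphi(x),h\rangle\ge|\xi|/2-2\e S.
$$
Put $t=\e c_0/(2S)$. Then $|th|\le\delta(x)$ by Lemma \ref{lm:Scale}. For small $\delta(x)$, Proposition \ref{prop:Monotone}, Taylor's formula and (\ref{eq:Scale}) yield
$$
t\,\langle D\varphi(x),h\rangle\le C_\e\delta(x)^\tau+CS^2t^2.
$$
Hence $|\xi|\le(C\e+C_\e'\delta(x)^\tau)S$, where $C$ depends only on $n$. Since $\e$ is arbitrary, the lemma follows.
\end{proof}

To use Lemma \ref{lm:Direction}, we must replace $S(x,2)$ by $m(x)$.

\begin{proposition}\label{prop:Harnack}
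For the potential of $\Omega$, we have $S(x,2)\le Cm(x)$ near $\partial\Omega$.
\end{proposition}

\begin{proof}
We work on $\Omega_j$ with $j$ large, drop the index, and prove $S(x,3)\le Cm(x)$ whenever $\delta(x)<\delta_0$. The constants $C,\delta_0$ will not depend on $j$, so (b) gives the assertion. We use the following consequence of (b) and the completeness of $g$: for a compact set $E\subset\Omega$, the $1$-neighborhoods of $E$ for the metrics $g^{(j)}$, $j$ large, all lie in one compact subset of $\Omega$.

By (c), there is $0<r_0\le1/2$ such that $\langle\nu(y),\nu(x)\rangle\ge1/2$ when $x$ is near $\partial\Omega$ and $y\in B(x,2r_0)$. Fix such an $x$ and put $u=\langle D\varphi,\nu(x)\rangle$. Given $\e>0$, Lemma \ref{lm:Direction} shows that for small $\delta(x)$,
$$
m/2-\e S(x,3)\le u\le m\qquad\text{on }B(x,2r_0).
$$
Let $u_0$ be a positive solution of $\Delta u_0=2u_0$ near $B(x,2)$ with $u_0(x)=1$; it is obtained by solving a Dirichlet problem. By Theorem \ref{th:Gradient}, $C^{-1}\le u_0\le C$ on $B(x,1)$. Then $u+2C\e S(x,3)u_0$ is a positive solution on $B(x,2r_0)$. Applying Theorem \ref{th:Gradient} to it, we get
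\begin{equation}\label{eq:AlmostHarnack}
S(x,r_0)\le C_0\big(m(x)+\e S(x,3)\big)\qquad\text{for }x\notin E.
\end{equation}
Here $C_0$ depends only on $n$, and $E\subset\Omega$ is a compact set depending on $\e$.

Fix $\kappa>2$ with $C_0e^{-\kappa r_0}\le1/4$, and then $\e$ with $C_0\e e^{3\kappa}\le1/4$. By (\ref{eq:Crude}), the function $y\mapsto m(y)e^{-\kappa d(x,y)}$ attains its maximum $M$ at some point $y$. Thus
\begin{equation}\label{eq:Max}
S(x,R)\le Me^{\kappa R},\qquad R\ge0.
\end{equation}
Lemma \ref{lm:Scale} gives $m(y)\ge M\ge c_0e^{-2\kappa}/\delta(x)$. On compact subsets of $\Omega$, $m$ is bounded uniformly in $j$. So $B(y,1)$ does not meet $E$ if $\delta(x)$ is small.

Suppose that $d(x,y)\ge r_0$. Let $y'$ be the point at distance $r_0$ from $y$ on a minimizing geodesic from $y$ to $x$. By (\ref{eq:Max}), we have $m(y')\le e^{-\kappa r_0}m(y)$ and $S(y',3)\le e^{3\kappa}m(y)$. Applying (\ref{eq:AlmostHarnack}) at $y'$, we get $m(y)\le m(y)/2$, a contradiction.

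Hence $d(x,y)<r_0$, and (\ref{eq:AlmostHarnack}) at $x$ gives
$$
M\le S(x,r_0)\le C_0m(x)+M/4.
$$
Thus $M\le2C_0m(x)$, and (\ref{eq:Max}) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Boundary}]
By Lemma \ref{lm:Scale}, Lemma \ref{lm:Direction} and Proposition \ref{prop:Harnack}, we have near $\partial\Omega$
\begin{equation}\label{eq:First}
m\ge c/\delta,\qquad D\varphi=m(\nu+o(1)),\qquad|h|_g\le Cm|h|,\qquad|D^2\varphi|\le Cm^2.
\end{equation}
This proves the first formula in (\ref{eq:Asymptotics}) and the boundedness of $w$.

Next, let $x$ be near $\partial\Omega$ and let $h$ be a unit vector with $\langle h,\nu(x)\rangle=0$. Every real linear form is the real part of a complex linear form. So there is a uniformly bounded complex linear form $\gamma$ such that $X(z)=h+\gamma(z-x)\nu(x)$ satisfies
$$
\langle\nu(z),X(z)\rangle=O(|z-x|^2).
$$
By (\ref{eq:Linear}), the function $u=2\Re f_X=\langle D\varphi,X\rangle+2\Re\gamma(\nu(x))$ solves $\Delta u=2u$. Fix $0<r\le1$. The ball $B(x,2r)$ has Euclidean diameter $O(r)$ by (c), and it leaves every compact set as $x\to\partial\Omega$. Hence (\ref{eq:First}) and Proposition \ref{prop:Harnack} give
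$$
|u|\le Cm(x)(r^2+o(1))\qquad\text{on }B(x,2r).
$$
By Theorem \ref{th:Gradient}, $|\nabla u(x)|\le Cm(x)(r+o(1)/r)$. As $r$ is arbitrary, $|\nabla u(x)|=o(m(x))$. The derivative of $u$ at $x$ along a Euclidean unit vector $e$ equals $D^2\varphi(h,e)+O(m)$. Its modulus is at most $|e|_g|\nabla u|=o(m^2)$. Thus $D^2\varphi(h,e)=o(m^2)$, which is the second formula in (\ref{eq:Asymptotics}).

It remains to prove (\ref{eq:Half}). Suppose that $w^*:=\limsup_{z\to\partial\Omega}w>1/2$. Choose $p\in\partial\Omega$ with $\limsup_{z\to p}w=w^*$, and put $h=\nu(p)$. Fix $r>0$ so small that $q(z):=(h,\nu(z))$ satisfies $|q|\ge1/2$ for $|z-p|\le r$. In this region, (\ref{eq:Asymptotics}) gives
$$
\varphi_h=\frac m2(q+o(1)),\quad\varphi_{h\bar h}=\frac{m^2}4(w|q|^2+o(1)),\quad\varphi_{hh}=\frac{m^2}4(wq^2+o(1)).
$$
Therefore
$$
W:=\frac{\varphi_{h\bar h}}{|\varphi_h|^2}=w+o(1),\qquad\frac{\varphi_{hh}}{\varphi_h^2}=w+o(1).
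$$
Since ${\rm Ric}=-g$, Bochner's formula for the holomorphic vector field $h$ gives $\Box\log\varphi_{h\bar h}\ge1$. From (\ref{eq:Linear}) and $\sum_l\varphi^{k\bar l}\varphi_{h\bar l}=h_k$, we get $\Box\log\varphi_h=1-\varphi_{hh}/\varphi_h^2$. Combining these, we obtain
\begin{equation}\label{eq:W}
\Box\log W\ge2W-1+o(1).
\end{equation}

Fix $\alpha>0$ with $1/2+\alpha<w^*$. By (c), there is $\sigma>0$ with $\sigma\Box|z|^2\le\alpha/2$ on $\Omega$. Let
$$
U=\{z\in\Omega:|z-p|<r,\ \delta(z)<\delta_1\},\qquad H=\log W-\sigma|z-p|^2+A\hat\rho.
$$
Choose $\delta_1$ so small that on $\overline U\cap\Omega$ the error in (\ref{eq:W}) has modulus at most $\alpha/2$ and $\log W\le\log w^*+\sigma r^2/2$. Then choose $A>0$ so large that
$$
H\le\log w^*-\sigma r^2/2\qquad\text{on }\partial U\cap\Omega.
$$
The function $H$ is bounded above on $U$, and $\sup_UH\ge\log w^*$ by the choice of $p$. Let $\chi$ be a smooth nondecreasing function which is constant below $\log w^*-\sigma r^2/3$ and equals the identity above $\log w^*-\sigma r^2/4$. Then $\chi(H)$ extends by a constant to a $C^2$ function on $\Omega$. The Omori-Yau maximum principle \cite{Yau75} provides points $z_k\in U$ with
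$$
H(z_k)\to\sup_UH,\qquad\limsup_{k\to\infty}\Box H(z_k)\le0.
$$
For large $k$ we have $W(z_k)\ge e^{H(z_k)}\ge1/2+\alpha$. Since $\hat\rho$ is psh, (\ref{eq:W}) gives $\Box H(z_k)\ge2\alpha-\alpha/2-\alpha/2=\alpha$. This contradiction proves (\ref{eq:Half}).
\end{proof}

\section{Isoperimetric inequality and applications}

\begin{proof}[Proof of Theorem \ref{th:Main}]
Let $V$ be a $C^1$ vector field on $\Omega$ which equals $2\nu/\langle D\varphi,\nu\rangle$ near $\partial\Omega$. By (\ref{eq:MA}), the volume form of $g$ is a constant multiple of $e^\varphi$ times Lebesgue measure. Hence $\dv_gV$ is the Euclidean divergence of $V$ plus $\langle D\varphi,V\rangle$. Theorem \ref{th:Boundary} now gives
\begin{equation}\label{eq:V}
\dv_gV=2-2w+o(1)\ge1-o(1),\qquad|V|_g^2=2w+o(1)\le1+o(1).
\end{equation}

Suppose that a $C^1$ vector field satisfies $\dv_g\ge a>0$ and $|\cdot|_g\le b$ on an open set. Then the divergence theorem gives
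$$
a\,{\rm Vol}_g(U)\le b\,{\rm Area}_g(\partial U),\qquad a\int u^2dV\le2b\int|u||\nabla u|\,dV
$$
for all smoothly bounded $U$ and all test functions $u$ compactly contained, respectively supported, in that set. The second inequality implies
$$
\int|\nabla u|^2dV\ge\frac{a^2}{4b^2}\int u^2dV.
$$
By (\ref{eq:V}), we may take $a$ and $b$ arbitrarily close to $1$ outside a compact set. This proves (\ref{eq:Isoperimetric}) with $c=1-\e$ near $\partial\Omega$, and also $\lambda_{\rm ess}(\Omega)\ge1/4$.

Finally, $\nabla|z|^2$ is bounded by (c), and $\Delta|z|^2>0$. So for large $A$, the field $V+A\nabla|z|^2$ is bounded and has divergence at least $1/2$ on all of $\Omega$. This proves (\ref{eq:Isoperimetric}) in general, and $\lambda(\Omega)>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Growth}]
For $p\in\partial\Omega$, put $y(t)=-\frac d{dt}\varphi(p-t\nu(p))$. Theorem \ref{th:Boundary} shows that $1/y\to0$ and $(1/y)'\le1/2+o(1)$ as $t\to0^+$, uniformly in $p$. Hence $ty(t)\ge2-o(1)$, which gives the first assertion.

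Put $v(R)={\rm Vol}_g\,B(x,R)$. The first assertion in the form just proved shows that $e^\varphi$ is not integrable, so $v(R)\to\infty$. By (\ref{eq:V}), the divergence theorem and the coarea formula, for every $\e>0$ we have
$$
(1+\e)v'(R)\ge(1-\e)v(R)-C_\e
$$
for almost every $R$. Integration gives the second assertion.
\end{proof}

\section{A domain with extremal essential spectrum}

We begin with a sequence of planar domains. The thrice-punctured sphere has finite hyperbolic area, so the bottom of its spectrum is $0$. It is the increasing union of the domains
$$
G_k=\{\zeta\in{\mathbb C}:1/k<|\zeta|<k,\ |\zeta-1|>1/k\},\qquad k\ge3.
$$
The Poincar\'e metric depends continuously on the domain (cf. \cite{Hejhal}), so $\lambda(G_k)\to0$. After applying similarities, we may assume that the closures $\overline G_k$ are pairwise disjoint, lie in the punctured unit disc, and shrink to $0$. Then $E=\{0\}\cup\bigcup\overline G_k$ is compact.

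Choose a subharmonic $\psi\in C^\infty({\mathbb C})$ such that $\psi_{\zeta\bar\zeta}$ vanishes exactly on $E$. Choose also a smooth, convex, nondecreasing, nonconstant function $\chi$ which vanishes on $(-\infty,n]$. Write $z=(z',z_n)$ and $\Psi(z')=\sum_{l<n}\psi(z_l)$, and define
$$
\Omega=\left\{z\in{\mathbb C}^n:|z_n|^2e^{\Psi(z')}+\chi(|z'|^2)<1\right\}.
$$
This is a bounded domain with a smooth psh defining function. On $\Omega\setminus\{z_n=0\}$, the function
$$
t=-\log|z_n|^2-\Psi(z')+\log\big(1-\chi(|z'|^2)\big)
$$
is positive, and $-\ddbar t\ge\ddbar\Psi$.

Fix $G=G_k$, and let $\phi$ be its potential. On $\Omega'=\{z\in\Omega:z'\in G^{n-1},\ z_n\ne0\}$ the function $t$ is pluriharmonic, and
$$
\varphi_0=\log\frac2{t^2|z_n|^2}+\sum_{l<n}\phi(z_l)
$$
solves (\ref{eq:MA}). The form $\omega_0=\ddbar\varphi_0$ is locally the product of the Poincar\'e metrics of $n-1$ copies of $G$ and a half-plane.

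\begin{lemma}\label{lm:Model}
As $t\to0$, we have $\varphi-\varphi_0\to0$, locally uniformly in $z'\in G^{n-1}$.
\end{lemma}

\begin{proof}
Replace $t$ by $t-\e$ in the definition of $\varphi_0$. This gives a solution of (\ref{eq:MA}) on $\Omega'\cap\{t>\e\}\subset\subset\Omega$ which tends to $+\infty$ at the boundary of that set. By the maximum principle it dominates $\varphi$. Letting $\e\to0$, we get $\varphi\le\varphi_0$.

For the lower bound, let $G'\supset\overline G$ be a slightly larger domain bounded by three circles, with potential $\phi'$. The set $E\setminus\overline G$ is compact. So there is $\tilde\phi\in C^\infty({\mathbb C})$ which equals $\phi'$ near $\overline G$ and satisfies $\tilde\phi_{\zeta\bar\zeta}\ge e^{\tilde\phi}$ near all of $E$. For small $t_0>0$, we then have
$$
2\psi_{\zeta\bar\zeta}/t_0+\tilde\phi_{\zeta\bar\zeta}\ge e^{\tilde\phi}
$$
on a disc containing the coordinate projections of $\Omega$. On $\{0<t\le t_0\}$, put
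$$
v=\log(2/t^2)+\Psi+\sum_{l<n}\tilde\phi(z_l)-At,\qquad A>0.
$$
Then
$$
\ddbar v\ge\frac2{t^2}\,i\partial t\wedge\bar\partial t+\sum_{l<n}e^{\tilde\phi(z_l)}\,i\,dz_l\wedge d\bar z_l.
$$
Since $|z_n|^{-2}\ge e^\Psi$, it follows that $\det(v_{j\bar k})\ge e^v$. The potentials of the domains $\Omega_j$ in \S\,3 are uniformly bounded below. So for large $A$ they all dominate $v$ on $\{t=t_0\}$, and hence on $\{t<t_0\}$ by the maximum principle. In the limit, $v\le\varphi$. On $\Omega'\cap\{t<t_0\}$ we conclude that
$$
0\le\varphi_0-\varphi\le\varphi_0-v=(1+A)t+\sum_{l<n}(\phi-\phi')(z_l).
$$
Now let $t\to0$, and then let $G'$ shrink to $G$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Example}]
Locally over $G^{n-1}$ we may write $\Psi=\Re f$ with $f$ holomorphic. Then $t=\Re\zeta$, where $\zeta=-2\log z_n-f(z')$. For $s>0$, use the coordinates $(z',\zeta/s)$. In these coordinates $\omega_0$ does not depend on $s$, while $\varphi-\varphi_0\to0$ locally uniformly as $s\to0$ by Lemma \ref{lm:Model}. Thus $\omega^l\to\omega_0^l$ weakly for $1\le l\le n$ (cf. \cite{BedfordTaylor}).

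All forms below are invariant under rotation of $z_n$, that is, under translation of $\Im\zeta$. In the rescaled coordinates, integration over the circles $\{z'={\rm const},\ t={\rm const}\}$ therefore only contributes a common factor $4\pi/s$. So we may pass to the limit in quotients of their integrals.

Let $0\ne u\in C_0^\infty(G^{n-1}\times(0,\infty))$, and put $u_s=u(z',t/s)$. As $s\to0$, the support of $u_s$ leaves every compact subset of $\Omega$. Its Rayleigh quotient is
$$
2n\int i\partial u_s\wedge\bar\partial u_s\wedge\omega^{n-1}\Big/\int u_s^2\,\omega^n.
$$
This tends to the corresponding quotient for $\omega_0$, which is independent of $s$. The half-plane factor of $\omega_0$ has the metric $|d\zeta|^2/t^2$, and
$$
\inf_{0\ne y\in C_0^\infty(0,\infty)}\int_0^\infty(y')^2\,dt\Big/\int_0^\infty\frac{y^2}{t^2}\,dt=\frac14.
$$
Taking $u$ to be a product of functions of the separate variables, we obtain
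$$
\lambda_{\rm ess}(\Omega)\le1/4+(n-1)\lambda(G_k).
$$
Letting $k\to\infty$ and using Theorem \ref{th:Main}, we get $\lambda_{\rm ess}(\Omega)=1/4$.

Suppose now that $\omega=d\vartheta$ with $\sup|\vartheta|_g<\infty$. Fix a nonzero nonnegative function $y\in C_0^\infty(G^{n-2}\times(0,\infty))$, and set
$$
\Theta_s=y(z_2,\dots,z_{n-1},t/s)\,\frac{i\partial t\wedge\bar\partial t}{s^2}\wedge\bigwedge_{l=2}^{n-1}i\,dz_l\wedge d\bar z_l.
$$
Locally, $\Theta_s$ is the pull-back of a nonnegative form of top degree under the holomorphic map $(z_2,\dots,z_{n-1},\zeta)$. Hence it is closed, positive and decomposable on $\Omega'$. For real $u=u(z_1)\in C_0^\infty(G)$, Stokes' theorem and the Cauchy-Schwarz inequality give
\begin{align*}
\int u^2\,\omega\wedge\Theta_s&=-2\int u\,du\wedge\vartheta\wedge\Theta_s\\
&\le C\left(\int u^2\,\omega\wedge\Theta_s\right)^{1/2}\left(\int i\partial u\wedge\bar\partial u\wedge\Theta_s\right)^{1/2},
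\end{align*}
where $C$ depends only on $\sup|\vartheta|_g$. Letting $s\to0$, we find
$$
\int_Gu^2\,\ddbar\phi\le C^2\int_Gi\partial u\wedge\bar\partial u.
$$
Thus $\lambda(G_k)\ge2/C^2$ for all $k$, which contradicts $\lambda(G_k)\to0$.
\end{proof}

\end{document}
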